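\documentclass[a4paper,11pt]{article}
\usepackage[margin=2.6cm]{geometry}
\usepackage{amsmath,amssymb,amsthm}
\usepackage{hyperref}

\newtheorem{theorem}{Theorem}
\newtheorem{lemma}{Lemma}
\newtheorem{prop}{Proposition}
\newtheorem{corollary}{Corollary}
\theoremstyle{remark}
\newtheorem{remark}{Remark}
\DeclareMathOperator{\Tr}{Tr}
\DeclareMathOperator{\diam}{diam}
\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\Lip}{Lip}
\DeclareMathOperator{\re}{Re}
\newcommand{\dd}{\mathrm{d}}
\newcommand{\ii}{\mathrm{i}}
\newcommand{\cD}{\mathcal{D}}
\newcommand{\cW}{\mathcal{W}}

\begin{document}

\title{Mott Gap for the Hubbard Model at Strong Coupling\\ in Any Dimension}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We prove that the half-filled Hubbard model with strong repulsion is a Mott insulator on every lattice, with no assumption on the state of the spins. Above an explicit coupling, the charge gap is bounded below uniformly in the volume, charged correlations decay exponentially at all temperatures, and the energy is exponentially insensitive to a threaded flux. The results extend to multi-orbital models and, on bipartite lattices, to unscreened Coulomb interactions. The proof carries the diagrammatic resummation of [Liu and Lu, arXiv:2408.04009] from bath contractions over to world lines of charge.
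\end{abstract}

\section{Introduction}

Many materials with a half-filled band are insulators, although band theory predicts that they conduct. Mott attributed this to the repulsion between electrons \cite{Mott}, and his mechanism underlies much of the physics of correlated materials \cite{IFT}. Its standard description is the Hubbard model \cite{Hubbard},
\begin{equation}\label{eq:hubbard}
H=-\sum_{x,y\in\Lambda}\sum_{s=\uparrow,\downarrow}t_{xy}c_{xs}^\dagger c_{ys}+\frac U2\sum_{x\in\Lambda}q_x^2,\qquad q_x=n_{x\uparrow}+n_{x\downarrow}-1,
\end{equation}
where $t_{xy}=\overline{t_{yx}}$ and $t_{xx}=0$. The interaction differs from $U\sum_xn_{x\uparrow}n_{x\downarrow}$ by a multiple of the conserved charge $Q=\sum_xq_x$.

This paper concerns the basic prediction for \eqref{eq:hubbard}. Let $E(k)$ be the lowest energy with $Q=k$. For large $U$, the charge gap $E(1)+E(-1)-2E(0)$ should stay positive as the volume grows. The density should then be pinned to one electron per site over an interval of chemical potentials.

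For the nearest-neighbor chain, the gap is known from the exact solution of Lieb and Wu \cite{LiebWu}. On bipartite lattices, the density is one at the symmetric chemical potential \cite{LLM}, and the charge susceptibility there is at most of order $1/U$ \cite{KuboKishi}. Neither fact gives a gap. Ueltschi's cluster expansion \cite{Ueltschi} controls the model at temperatures well above $t^2/U$. A dressed number of doubly occupied sites is conserved up to a very small error \cite{ADHH}, but that error is extensive, whereas the gap is of order one. For the related attractive model, a gap for a restricted class of single-fermion excitations is obtained in \cite{GKY}. We know of no earlier proof of the Mott gap for the usual Hubbard model in two or more dimensions.

The difficulty comes from the spins. At $t=0$ there are $2^{|\Lambda|}$ ground states, and for $t\neq0$ one expects gapless magnets or spin liquids. Quantum Pirogov--Sinai theory \cite{BKU,DFF} needs finitely many stable classical configurations, and stability theorems such as \cite{DRS} need a gap to all excitations. The proof of the Mott phase for spinless bosons \cite{FFU} likewise starts from a unique state.

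Our main results (Theorems~\ref{thm:bound} and~\ref{thm:mott}) do not require any control of the spins. For \eqref{eq:hubbard} on an arbitrary finite graph with $\max_x\sum_y|t_{xy}|\leq\kappa$, the method gives
\begin{equation}\label{eq:headline}
E(k)\geq E(0)+|k|\sqrt{(U/2-\kappa)^2-2\kappa^2}\qquad\text{whenever }U>2(1+\sqrt2)\kappa .
\end{equation}
In the same range we prove exponential decay of all charged correlations, and the insensitivity to flux by which Kohn characterized insulators \cite{Kohn}.

The key idea is taken from Liu and Lu \cite{LiuLu}, who proved the error bound of \cite{Mascherpa} for open quantum systems. They write a perturbed bath correlation function as $B+\Delta B$ and mark the arcs of each diagram that carry $\Delta B$. All unmarked arcs are summed back into the full propagator, which is bounded by unitarity. The resulting bound involves $\Delta B$ alone. A similar resummation appears in the theory of fault tolerance \cite{AKP,NgPreskill}. Here we mark the world lines of charge that feel a chemical potential or a flux. Everything else, including the processes that generate spin exchange, sums back to a physical Hamiltonian with some sites frozen (Lemma~\ref{lem:identity}). H\"older's inequality for traces then takes the place of unitarity. The other ingredients are classical: paths of holes \cite{BrinkmanRice}, space-time polymers \cite{BKU,FFU}, and the use of trace inequalities in Peierls estimates \cite{FrohlichLieb}.

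\smallskip

Section~\ref{sec:pre} sets up a general class of lattice models and their diagrams. The main results are stated and proved in Section~\ref{sec:main}. Section~\ref{sec:hubbard} treats the Hubbard model and derives \eqref{eq:headline}, and Section~\ref{sec:conclusion} discusses what remains open.

\section{Lattice Models and Diagrammatic Representations}\label{sec:pre}

\subsection{Preliminary: local charges and the Dyson series}

Let $\Lambda$ be a finite metric space. Each site carries fermion modes, spins, or both, with a state space of dimension at most $d$, where $d\geq2$. All Hamiltonian terms, charges and projections below are even in the fermion operators. They therefore commute with every operator of disjoint support.

Each site has a self-adjoint charge $q_x$ with integer spectrum, and $Q=\sum_xq_x$. Let $\pi_x^0$ be the projection onto $q_x=0$, which may have any rank. We split the rest of the on-site space into rank-one projections $\pi_x^\alpha$, $\alpha\neq0$, each with a definite charge $q(\alpha)\neq0$. We call $\alpha$ a \emph{label}. It is \emph{neutral} if $\alpha=0$ and \emph{charged} otherwise. The Hamiltonian is
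\begin{equation}\label{eq:H}
H=H_0+\sum_{Y\subset\Lambda}\Phi_Y .
\end{equation}
Here $H_0$ is self-adjoint and commutes with every $\pi_x^\alpha$. Each $\Phi_Y$ is self-adjoint, is supported in $Y$, and commutes with $Q$. For $0<\beta<\infty$ we write
\[
Z(\mu)=\Tr e^{-\beta(H-\mu Q)},\quad Z=Z(0),\quad \langle A\rangle=Z^{-1}\Tr(e^{-\beta H}A),\quad A(\tau)=e^{\tau H}Ae^{-\tau H}.
\]
The Dyson series of the partition function is
\begin{equation}\label{eq:dyson}
Z=\sum_{n=0}^\infty(-1)^n\sum_{Y_1,\dots,Y_n}\int_{0<\tau_1<\dots<\tau_n<\beta}
\Tr\big(e^{-(\beta-\tau_n)H_0}\Phi_{Y_n}\cdots e^{-(\tau_2-\tau_1)H_0}\Phi_{Y_1}e^{-\tau_1H_0}\big)\,\dd\tau .
\end{equation}
Throughout, $\tau_0=0$ and $\tau_{n+1}=\beta$.

\subsection{Diagrammatic representations and the freezing condition}

Insert $1=\prod_x\sum_\alpha\pi_x^\alpha$ in each time interval of \eqref{eq:dyson}. The label at $x$ can change only when a term with $Y\ni x$ acts, and it is periodic in time. We draw the result on $\Lambda\times\mathbb T$, where $\mathbb T=\mathbb R/\beta\mathbb Z$.
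\begin{itemize}
\item A \emph{vertex} $v$ consists of a time, a set $Y_v$, and labels $\alpha_x^-,\alpha_x^+$ for each $x\in Y_v$. These labels sit on its $2|Y_v|$ \emph{legs}, which point backward and forward in time. The vertex carries the operator
\[
\Phi_v=\Big(\prod_{x\in Y_v}\pi_x^{\alpha_x^+}\Big)\Phi_{Y_v}\Big(\prod_{x\in Y_v}\pi_x^{\alpha_x^-}\Big).
\]
We keep only vertices with $\Phi_v\neq0$, so every vertex conserves charge.
\item Finitely many vertices at distinct times cut the circles $\{x\}\times\mathbb T$ into \emph{segments}. An uncut circle counts as one segment. A \emph{diagram} $\cD$ is such a set of vertices together with a label on each segment that agrees with the legs at its ends.
\item Two charged segments are adjacent if they end at a common vertex. A \emph{polymer} $\gamma$ of $\cD$ is a connected component of charged segments, together with the vertices at their ends. Vertices whose legs are all neutral belong to no polymer.
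\end{itemize}
Distinct polymers are \emph{compatible} if they occur together in some diagram. We write $\dd\cD$ and $\dd\gamma$ for summation over the discrete data and integration over the ordered vertex times.

Let $Q(\gamma)$ be the total charge on the segments of $\gamma$ at a given time. By charge conservation it does not depend on that time. We also put
\[
\ell(\gamma)=\sum_{\text{segments of }\gamma}|\text{charge}|\times\text{length},\qquad\text{so that}\quad\ell(\gamma)\geq\beta|Q(\gamma)|.
\]
Let $w(\cD)$ be the term of \eqref{eq:dyson} with the projections of $\cD$ inserted. It is complex in general. For a bounded measurable function $\theta$ on polymers, define
\begin{equation}\label{eq:Ztheta}
Z_\theta=\int w(\cD)\prod_{\gamma\text{ polymer of }\cD}\theta(\gamma)\,\dd\cD .
\end{equation}
Then $Z_1=Z$, and the choice $\theta(\gamma)=e^{\beta\mu Q(\gamma)}$ gives $Z(\mu)$.

\begin{prop}\label{prop:ac}
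The series \eqref{eq:Ztheta} converges absolutely.
\end{prop}
\begin{proof}
Let $|\theta|\leq b$ with $b\geq1$. A diagram with $n$ vertices has at most $n+|\Lambda|$ polymers. For given times and supports, there are at most $d^{(n+1)|\Lambda|}$ choices of labels. The absolute values of the terms of order $n$ therefore add up to at most
\[
b^{n+|\Lambda|}\,d^{(n+2)|\Lambda|}\,e^{\beta\|H_0\|}\,\frac1{n!}\Big(\beta\sum_Y\|\Phi_Y\|\Big)^n,
\]
which is summable in $n$.
\end{proof}

We need one hypothesis. For $X\subset\Lambda$ and charged labels $\sigma=(\sigma_x)_{x\in X}$, define the commuting operators
\[
\Pi_\sigma=\prod_{x\in X}\pi_x^{\sigma_x},\qquad H_X=H_0+\sum_{Y\cap X=\emptyset}\Phi_Y .
\]
We say that the \emph{freezing condition} holds with rate $u$ if, for all $X$ and $\sigma$,
\begin{equation}\label{eq:freeze}
\Tr\big(\Pi_\sigma e^{-\beta H_X}\big)\leq Z\exp\Big(-\beta u\sum_{x\in X}|q(\sigma_x)|\Big).
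\end{equation}
This condition concerns only charges that cannot move, which makes it easy to check. Fix $K>0$ with
\begin{equation}\label{eq:K}
\max_x\sum_{Y\ni x}(2d)^{2|Y|}e^{\diam Y}\|\Phi_Y\|\leq K .
\end{equation}
We say that $H_0$ has \emph{on-site charge gap} $g$ if $H_0=\sum_xh_x$, where $h_x$ acts at $x$, commutes with the $\pi_x^\alpha$, satisfies $h_x\geq g|q_x|$, and has $0$ as an eigenvalue.

\begin{prop}\label{prop:freeze}
If $H_0$ has on-site charge gap $g>K$, then \eqref{eq:freeze} holds with $u=g-K$.
\end{prop}
\begin{proof}
Let $Z_{\Lambda\setminus X}$ be the partition function of the sites outside $X$, with the terms supported there. In $H_X$ the sites of $X$ are decoupled. Hence the left side of \eqref{eq:freeze} is at most $e^{-\beta g\sum_x|q(\sigma_x)|}Z_{\Lambda\setminus X}$. Since $\|H-H_X\|\leq K|X|$,
\[
Z\geq e^{-\beta K|X|}\Tr e^{-\beta H_X}\geq e^{-\beta K|X|}Z_{\Lambda\setminus X}.
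\]
The claim follows from $|X|\leq\sum_x|q(\sigma_x)|$.
\end{proof}

\section{Main Results}\label{sec:main}

Our first result bounds the change of the partition function under an arbitrary reweighting of polymers. Define the positive measure
\begin{equation}\label{eq:nu}
\dd\nu(\gamma)=e^{-u\ell(\gamma)}\prod_{v\in\gamma}\|\Phi_v\|\,\dd\gamma .
\end{equation}

\begin{theorem}\label{thm:bound}
Suppose that the freezing condition holds with rate $u$. For every bounded measurable $\theta$,
\begin{equation}\label{eq:bound}
\Big|\frac{Z_\theta}{Z}-1\Big|\leq\exp\Big(\int|\theta(\gamma)-1|\,\dd\nu(\gamma)\Big)-1 .
\end{equation}
\end{theorem}

Polymers with $\theta(\gamma)=1$ do not enter the right side. For a chemical potential these include all virtual charge fluctuations, whose total weight grows like $\beta|\Lambda|$.

To describe a flux, we call $\widetilde H=H_0+\sum_Y\widetilde\Phi_Y$ a \emph{twist} of $H$ if
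\[
\widetilde\Phi_Y=e^{\ii\sum_x\varphi_Y(x)q_x}\,\Phi_Y\,e^{-\ii\sum_x\varphi_Y(x)q_x}
\]
with real functions $\varphi_Y$. The twist is \emph{flat at scale} $R$ if, for every $\Omega\subset\Lambda$ of diameter at most $R$, a single function $\varphi$ can be used for all $Y\subset\Omega$. For example, an Aharonov--Bohm flux through a large nearest-neighbor torus of side $L$ is flat at scale $L/4$.

\begin{theorem}\label{thm:mott}
Suppose that $H_0$ has on-site charge gap $g>2K$. Put $m=g-2K$, $a=1$ and $C=\max(4d^2,2K)$. The following hold for all $\Lambda$ and $\beta$.
\begin{enumerate}
\item[(i)] For complex $\mu$ with $|\re\mu|\leq m$,
\[
\Big|\frac{Z(\mu)}Z-1\Big|\leq\exp\Big(C|\Lambda|e^{-\beta(m-|\re\mu|)}\Big)-1 .
\]
\item[(ii)] Let $A$ and $B$ be supported in $S$ and $S'$, with $[Q,A]=-kA$, $[Q,B]=kB$ and $k\neq0$. For $0\leq\tau\leq\beta$,
\[
|\langle A(\tau)B\rangle|\leq C^{|S|+|S'|}\|A\|\|B\|\,e^{-m|k|\min(\tau,\beta-\tau)}\,e^{-a\dist(S,S')}.
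\]
\item[(iii)] If a twist is flat at scale $R$, its partition function $\widetilde Z$ satisfies
\[
\beta^{-1}|\log\widetilde Z-\log Z|\leq C|\Lambda|e^{-aR}.
\]
\end{enumerate}
\end{theorem}

Parts (ii) and (iii) pass to ground states as $\beta\to\infty$. With $k=2$, part (ii) excludes superconducting long-range order for every local pairing operator. Part (i) gives the gap and the density plateau.

\begin{corollary}\label{cor:gap}
If (i) holds for all $\beta$, then $E(k)\geq E(0)+m|k|$ for all $k$. Moreover, for real $\mu$ with $|\mu|\leq m-1/\beta$, the mean charge at chemical potential $\mu$ satisfies
\[
|\langle Q\rangle_\mu|\leq4C|\Lambda|e^{-\beta(m-|\mu|)} .
\]
\end{corollary}

The proofs rest on two lemmas. The first is the counterpart of the resummation identity in \cite{LiuLu}. Let $\Gamma$ be a compatible family of polymers, with vertices $v_1,\dots,v_n$ at times $\tau_1<\dots<\tau_n$. During $(\tau_j,\tau_{j+1})$ its segments occupy a set $X_j$ with labels $\sigma_j$. Define
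\begin{equation}\label{eq:W}
G_j=\Pi_{\sigma_j}e^{-(\tau_{j+1}-\tau_j)H_{X_j}},\qquad
\cW(\Gamma)=(-1)^n\Tr\big(G_n\Phi_{v_n}G_{n-1}\cdots\Phi_{v_1}G_0\big).
\end{equation}
For a family that is not compatible, set $\cW=0$.

\begin{lemma}\label{lem:identity}
The total weight of the diagrams in which every member of $\Gamma$ is a polymer equals $\cW(\Gamma)$. Consequently,
\begin{equation}\label{eq:identity}
Z_\theta-Z=\sum_{r=1}^\infty\frac1{r!}\int\cW(\{\gamma_1,\dots,\gamma_r\})\prod_{i=1}^r\big(\theta(\gamma_i)-1\big)\,\dd\gamma_1\cdots\dd\gamma_r .
\end{equation}
\end{lemma}

The simplest term shows how this works. In the Hubbard model, let $\gamma$ be a double occupancy that stays at $x$ for all times. The diagrams containing $\gamma$ have no hop at $x$ and are unrestricted elsewhere. They add up to $e^{-\beta U/2}Z_{\Lambda\setminus\{x\}}$. We cannot compute this partition function, but we can compare it with $Z$. When the charge moves, the frozen site moves with it, and the comparison is made on each time interval separately. We now give the general argument.

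\begin{proof}
Consider a diagram containing $\Gamma$. Any further vertex at a time in $(\tau_j,\tau_{j+1})$ has support disjoint from $X_j$, since otherwise it would cut a segment of $\Gamma$.

Conversely, add any vertices with such supports and label the remaining segments consistently. The segments of $\Gamma$ are not cut. No new charged segment ends at a vertex of $\Gamma$, because the charged legs of these vertices are already in use. So every member of $\Gamma$ is a polymer of the resulting diagram.

We may sum freely over the labels outside $X_j$ during $(\tau_j,\tau_{j+1})$. Indeed, inconsistent choices vanish by orthogonality of the projections, including those contained in the $\Phi_{v_j}$. This sum removes the inserted projections outside $X_j$ and leaves $\Pi_{\sigma_j}$. The sum over the added vertices in the interval is then the Dyson series of $e^{-(\tau_{j+1}-\tau_j)H_{X_j}}$. This proves the first claim.

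For the second claim, expand
\[
\prod_\gamma\theta(\gamma)=\sum_\Gamma\prod_{\gamma\in\Gamma}\big(\theta(\gamma)-1\big)
\]
in \eqref{eq:Ztheta}, where $\Gamma$ runs over all subsets of the polymers of $\cD$. Proposition~\ref{prop:ac}, applied to $1+|\theta-1|$, allows us to sum first over $\cD$ with $\Gamma$ fixed. The empty set contributes $Z$. Integrating over the ordered times of each $\gamma_i$ separately produces each interlacing of these times once. A set of $r$ polymers can be listed in $r!$ orders, which gives the factor $1/r!$.
\end{proof}

The second lemma is a tree bound of the usual kind. A \emph{root} is a vertex whose time, support and labels are fixed. It need not come from a term of $H$.

\begin{lemma}\label{lem:count}
Fix one or more roots with $r$ legs in total. Integrating over the other vertices of the polymers that contain all the roots, we have
\begin{equation}\label{eq:count}
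\int e^{-K\ell(\gamma)}\prod_{v\text{ not a root}}e^{\diam Y_v}\|\Phi_v\|\,\dd\gamma\leq2^r .
\end{equation}
\end{lemma}
\begin{proof}
Define a \emph{branch} at a leg on site $x$ recursively. It is either empty, or it consists of the following data:
\begin{itemize}
\item a length $s>0$;
\item a vertex $v$ with $Y_v\ni x$, placed at time distance $s$ in the direction of the leg;
\item a branch at each leg of $v$.
\end{itemize}
The weight of a branch is the product of $e^{-Ks}e^{\diam Y_v}\|\Phi_{Y_v}\|$ over its vertices. Let $T_j$ be the total weight of the branches of depth at most $j$, maximized over the starting leg. Then $T_0=1$. If $T_j\leq2$, then \eqref{eq:K} gives
\[
T_{j+1}\leq1+\int_0^\infty e^{-Ks}\,\dd s\;\max_x\sum_{Y\ni x}d^{2|Y|}\,2^{2|Y|}\,e^{\diam Y}\|\Phi_Y\|\leq2 .
\]
Hence all finite branches at a leg have total weight at most $2$.

A polymer containing a root is determined by its vertices, since each charged leg extends along its circle to the next vertex of the polymer. By a fixed rule, choose a spanning forest of its segments in which every vertex is joined to exactly one root. This encodes the polymer injectively as a list of $r$ branches. The change of variables from vertex times to the lengths of the forest segments preserves Lebesgue measure. Finally, $\ell(\gamma)$ is at least the total length of the forest, and $\|\Phi_v\|\leq\|\Phi_{Y_v}\|$. This proves \eqref{eq:count}.
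\end{proof}

With both lemmas in hand, we turn to the main results.

\begin{proof}[Proof of Theorem~\ref{thm:bound}]
Put $p_j=\beta/(\tau_{j+1}-\tau_j)$, so that $\sum_j1/p_j=1$. By \eqref{eq:freeze}, the Schatten norm of $G_j$ satisfies
\[
\|G_j\|_{p_j}=\Big(\Tr\Pi_{\sigma_j}e^{-\beta H_{X_j}}\Big)^{1/p_j}
\leq Z^{1/p_j}\exp\Big(-u(\tau_{j+1}-\tau_j)\sum_{x\in X_j}|q(\sigma_{j,x})|\Big).
\]
Apply H\"older's inequality to \eqref{eq:W}, with these norms for the $G_j$ and the operator norm for the vertices. We obtain
\begin{equation}\label{eq:holder}
|\cW(\Gamma)|\leq Z\prod_{\gamma\in\Gamma}\Big(e^{-u\ell(\gamma)}\prod_{v\in\gamma}\|\Phi_v\|\Big).
\end{equation}
The $r$-th term of \eqref{eq:identity} is therefore at most $Z\big(\int|\theta-1|\,\dd\nu\big)^r/r!$ in absolute value. Summing over $r\geq1$ gives \eqref{eq:bound}.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:mott}]
By Proposition~\ref{prop:freeze} we may take $u=m+K$. We use the factor $e^{-K\ell}$ in \eqref{eq:nu} for Lemma~\ref{lem:count}, and the factor $e^{-m\ell}$ for the decay.

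(i) Take $\theta=e^{\beta\mu Q(\gamma)}$. Only polymers with $Q(\gamma)\neq0$ contribute to \eqref{eq:bound}. For these, $\ell(\gamma)\geq\beta|Q(\gamma)|$ gives
\[
|\theta(\gamma)-1|\,e^{-m\ell(\gamma)}\leq2e^{-\beta(m-|\re\mu|)} .
\]
Such a polymer has a charged segment through some point $(x,0)$. Regard this point as a root with two legs. There are at most $d|\Lambda|$ choices for its site and label. Lemma~\ref{lem:count} now gives
\[
\int|\theta-1|\,\dd\nu\leq8d|\Lambda|e^{-\beta(m-|\re\mu|)},
\]
and $8d\leq C$.

(ii) By continuity we may assume $0<\tau<\beta$. Expand both exponentials in
\[
Z\langle A(\tau)B\rangle=\Tr\big(e^{-(\beta-\tau)H}Ae^{-\tau H}B\big).
\]
The diagrams now have two external vertices, carrying $B$ at time $0$ and $A$ at time $\tau$. The vertex $B$ changes the charge by $k\neq0$. It therefore has a charged leg and belongs to a polymer $\gamma$. The charge of $\gamma$ is periodic in time, so $\gamma$ also contains $A$.

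Group the diagrams according to $\gamma$. The proofs of the first claim of Lemma~\ref{lem:identity} and of \eqref{eq:holder} apply without change to $\Gamma=\{\gamma\}$. They give
\begin{equation}\label{eq:corr}
|\langle A(\tau)B\rangle|\leq\|A\|\|B\|\int_{\gamma\ni A,B}e^{-u\ell(\gamma)}\prod_{v\neq A,B}\|\Phi_v\|\,\dd\gamma .
\end{equation}
For some integer $j$, the charge of $\gamma$ is $j+k$ on $(0,\tau)$ and $j$ on $(\tau,\beta)$. Thus
\[
\ell(\gamma)\geq|j+k|\tau+|j|(\beta-\tau)\geq|k|\min(\tau,\beta-\tau).
\]
Since $\gamma$ is connected, $\sum_{v\neq A,B}\diam Y_v\geq\dist(S,S')$. The external vertices have $r=2|S|+2|S'|$ legs and at most $d^r$ labelings. Lemma~\ref{lem:count} yields the claim with prefactor $(2d)^r\leq C^{|S|+|S'|}$.

(iii) The twist multiplies $\Phi_v$ by the phase
\[
\exp\Big(\ii\sum_{x\in Y_v}\varphi_{Y_v}(x)\big(q(\alpha_x^+)-q(\alpha_x^-)\big)\Big).
\]
This phase is $1$ for a vertex outside all polymers. Hence $\widetilde Z=Z_\theta$, where $\theta(\gamma)$ is the product of the phases in $\gamma$.

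Suppose that $\sum_{v\in\gamma}\diam Y_v\leq R$. Then all these supports lie in a set of diameter at most $R$, and one function $\varphi$ serves for all of them. The two ends of each segment contribute opposite phases, so $\theta(\gamma)=1$.

For the other polymers, use $|\theta-1|\leq2$ and take any vertex as the root. Lemma~\ref{lem:count} and \eqref{eq:K} give
\[
\int|\theta-1|\,\dd\nu\leq2e^{-R}\beta\sum_Y(2d)^{2|Y|}e^{\diam Y}\|\Phi_Y\|\leq2K\beta|\Lambda|e^{-R}.
\]
By Theorem~\ref{thm:bound}, $\log(\widetilde Z/Z)\leq C\beta|\Lambda|e^{-R}$. The hypotheses are symmetric in $H$ and $\widetilde H$, so the same bound holds for $\log(Z/\widetilde Z)$.
\end{proof}

\begin{proof}[Proof of Corollary~\ref{cor:gap}]
Choose $\mu=\pm m$ with the sign of $k$. Part (i) gives
\[
e^{-\beta(E(k)-m|k|)}\leq Z(\mu)\leq e^{C|\Lambda|}Z .
\]
Letting $\beta\to\infty$ at fixed $\Lambda$, we find $E(k)-m|k|\geq\min_jE(j)$. The minimum is therefore attained only at $j=0$, and the first claim follows.

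The function $p(\mu)=\log(Z(\mu)/Z)$ is convex with $p(0)=0$, so $p(\mu)\geq-p(-\mu)$. With (i), this gives $|p(\mu)|\leq C|\Lambda|e^{-\beta(m-|\mu|)}$. By convexity, $\langle Q\rangle_\mu=p'(\mu)/\beta$ lies between $p(\mu)-p(\mu-1/\beta)$ and $p(\mu+1/\beta)-p(\mu)$. The second claim follows because $1+e<4$.
\end{proof}

\begin{remark}
Theorem~\ref{thm:mott} covers multi-orbital and $SU(N)$ Hubbard models at any integer filling $n_0$ and large $U$. Take $q_x=n_x-n_0$ and $h_x=Uq_x^2/2$, and put the hopping, Hund's coupling, spin-orbit coupling and short-range interactions into $\Phi$. It also gives a pairing gap in the strongly attractive Hubbard model at any chemical potential $\mu'$. For this, take $q_x=n_{x\uparrow}-n_{x\downarrow}$ and $h_x=|U|q_x^2/2-\mu'(n_x-1)+|\mu'|$.
\end{remark}

\section{Example: Hubbard Model}\label{sec:hubbard}

In the Hubbard model the polymers are single loops, which can be counted much more accurately. We also allow a long-range interaction, so that
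\begin{equation}\label{eq:extended}
H_0=\frac U2\sum_xq_x^2+\sum_{x,y}V_{xy}q_xq_y,\qquad
\Phi_{\{x,y\}}=-\sum_s\big(t_{xy}c_{xs}^\dagger c_{ys}+t_{yx}c_{ys}^\dagger c_{xs}\big).
\end{equation}
The labels are $+$ for a doubly occupied site, $-$ for an empty site, and $0$ for a singly occupied site. Distances refer to the graph of nonzero hoppings, which we take to be connected.

\begin{theorem}\label{thm:hubbard}
Let $\max_x\sum_y|t_{xy}|\leq\kappa$ and $U>2(1+\sqrt2)\kappa$, and put
\[
m_*=\sqrt{(U/2-\kappa)^2-2\kappa^2}.
\]
Suppose either that $V=0$, or that the graph is bipartite and $V$ is a real positive semidefinite matrix. Then for every $0<m<m_*$, statements (i)--(iii) of Theorem~\ref{thm:mott} hold with constants $a,C>0$ that depend only on $U$, $\kappa$ and $m$. In particular, $E(k)\geq E(0)+m_*|k|$.
\end{theorem}

No bound on the strength or range of $V$ is required. Thus $V$ may be the Coulomb energy of identical charge clouds centered at the sites.

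\begin{proof}
\emph{Step 1: the freezing condition holds with $u=U/2$.}
Let $Z_{\Lambda\setminus X}$ be the partition function of \eqref{eq:extended} on $\Lambda\setminus X$. Compress $H$ to the subspace in which each site of $X$ holds one electron with spin up. The result is the Hamiltonian on $\Lambda\setminus X$. By the min--max principle, $Z_{\Lambda\setminus X}\leq Z$. It remains to show
\begin{equation}\label{eq:static}
\Tr\big(\Pi_\sigma e^{-\beta H_X}\big)\leq e^{-\beta u|X|}Z_{\Lambda\setminus X}.
\end{equation}
For $V=0$ this is an equality.

In the bipartite case we use the well-known positivity of the auxiliary-field representation at half filling \cite{Hirsch,KuboKishi}. For an integer $N$, let $\varphi_1,\dots,\varphi_N$ be independent centered Gaussian vectors in $\mathbb R^\Lambda$ with
\[
\mathbb E\,e^{\ii\varphi_j\cdot q}=\exp\Big(-\frac\beta N\Big[u\sum_{x\notin X}q_x^2+\sum_{x,y}V_{xy}q_xq_y\Big]\Big).
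\]
Let $T$ be the hopping operator of one spin species on $\Lambda\setminus X$. On the Fock space of that species, set
\[
F(\varphi)=\Tr\prod_{j=1}^N\Big(e^{-\beta T/N}e^{\ii\sum_{x\notin X}\varphi_j(x)(n_x-1/2)}\Big).
\]
The Trotter formula gives
\[
\Tr\big(\Pi_\sigma e^{-\beta H_X}\big)=e^{-\beta u|X|}\lim_{N\to\infty}\mathbb E\Big[e^{\ii\sum_j\sum_{x\in X}\varphi_j(x)q(\sigma_x)}F(\varphi)^2\Big],
\qquad Z_{\Lambda\setminus X}=\lim_{N\to\infty}\mathbb E\,F(\varphi)^2 .
\]
Let $\eta_x=\pm1$ on the two sublattices. The antiunitary transformation $c_x\mapsto\eta_xc_x^\dagger$ fixes both $T$ and $\ii(n_x-1/2)$. Hence $F$ is real and $F^2\geq0$. Bounding the phase by $1$ proves \eqref{eq:static}. This step allows complex hoppings, so it also applies to every twist of $H$.

\emph{Step 2: a bound on paths.}
Orient the $+$ segments forward in time and the $-$ segments backward. A vertex that moves an electron from $x$ to $y$ has exactly two charged legs: one is incoming at $x$, and the other is outgoing at $y$. Every polymer is therefore an oriented loop. The four kinds of vertices are as follows.
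\begin{center}
\begin{tabular}{cccc}
incoming & outgoing & change of $(n_x,n_y)$ & $\|\Phi_v\|$\\ \hline
$+$ & $+$ & $(2,1)\to(1,2)$ & $|t_{xy}|$\\
$-$ & $-$ & $(1,0)\to(0,1)$ & $|t_{xy}|$\\
$+$ & $-$ & $(2,0)\to(1,1)$ & $\sqrt2\,|t_{xy}|$\\
$-$ & $+$ & $(1,1)\to(0,2)$ & $\sqrt2\,|t_{xy}|$
\end{tabular}
\end{center}

Consider oriented paths that start at a given point with a given sign $\epsilon_0$. A path with $n$ hops has segments with signs $\epsilon_0,\dots,\epsilon_n$ and lengths $s_0,\dots,s_n$. In all our applications the last segment stops at a prescribed point or external vertex, so $s_n$ is determined by the other data. The weight of the path is $\prod_je^{-us_j}\prod_v\|\Phi_v\|$, and its time displacement is $\delta=\sum_j\epsilon_js_j$.

Multiply the weight by $e^{\lambda\delta}$, where $\lambda=\pm m$. The last segment contributes a factor at most $1$. Integrate over the other lengths and sum over the sites. For given $n$ and $\epsilon_n$, the result is at most $(M_\lambda^n)_{\epsilon_0\epsilon_n}$, where
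\[
M_\lambda=\kappa\begin{pmatrix}u-\lambda&0\\0&u+\lambda\end{pmatrix}^{-1}\begin{pmatrix}1&\sqrt2\\ \sqrt2&1\end{pmatrix}.
\]
The Perron eigenvalue of $M_\lambda$ is below $1$ exactly when
\[
\begin{pmatrix}u-\kappa-\lambda&-\sqrt2\kappa\\-\sqrt2\kappa&u-\kappa+\lambda\end{pmatrix}
\]
is positive definite. This holds because $u>\kappa$ and $|\lambda|<m_*$. Choose $a>0$ so that $e^aM_{\pm m}$ still has spectral radius below $1$. Summing the geometric series and using $e^{m|\delta|}\leq e^{m\delta}+e^{-m\delta}$, we obtain
\begin{equation}\label{eq:path}
\int_{\text{paths}}e^{m|\delta|+an}\times\text{weight}\leq C_0,
\end{equation}
where $C_0\geq1$ depends only on $U$, $\kappa$ and $m$.

\emph{Step 3: the three estimates.}
We repeat the proof of Theorem~\ref{thm:mott}, with \eqref{eq:path} in place of Lemma~\ref{lem:count}.

For (i), a loop with $Q(\gamma)\neq0$ is a path from some point $(x,0)$ back to itself, with $\delta=\beta Q(\gamma)$. There are $2|\Lambda|$ choices of $x$ and $\epsilon_0$. Therefore
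\[
\int|e^{\beta\mu Q(\gamma)}-1|\,\dd\nu\leq4C_0|\Lambda|e^{-\beta(m-|\re\mu|)} .
\]

For (ii), use \eqref{eq:corr}. The external vertices have at most $9^{|S|+|S'|}$ labelings. For each labeling, $\gamma$ consists of at most $2(|S|+|S'|)$ paths that start and end at external legs. The numbers of outgoing and incoming legs at $B$ differ by $k$, so at least $|k|$ paths join $A$ and $B$. Each of these has $|\delta|\geq\min(\tau,\beta-\tau)$ and $n\geq\dist(S,S')$. Applying \eqref{eq:path} to every path gives (ii).

For (iii), only loops with more than $R$ hops contribute. Cut such a loop at one vertex. The sum and integral over that vertex, weighted by its norm, is at most $6\kappa\beta|\Lambda|$. The rest is a path with more than $R-1$ hops, whose total weight is at most $C_0e^{-a(R-1)}$. This gives (iii).

Finally, apply Corollary~\ref{cor:gap} and let $m\uparrow m_*$.
\end{proof}

\begin{remark}
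The charge gap is at least $2m_*=U-2\kappa-O(\kappa^2/U)$. The first two terms cannot be improved in general: the chain has $\kappa=2t$ and gap $U-4t+O(t^2/U)$ \cite{LiebWu}. For nearest-neighbor hopping $t>0$, the theorem applies when $U\geq14.5\,t$ on the honeycomb lattice, $U\geq19.4\,t$ on the square and kagome lattices, and $U\geq29\,t$ on the triangular and cubic lattices.
\end{remark}

\paragraph{Charge fluctuations.}
Insulators are also characterized by small charge fluctuations at long wavelengths \cite{RestaSorella}. On bipartite lattices, Lemma~\ref{lem:identity} gives this property too.

\begin{corollary}\label{cor:fluct}
In Theorem~\ref{thm:hubbard}, let the graph be bipartite, the hoppings real, and $V=0$. There is $C'=C'(U,\kappa,m)$ such that, for every real function $f$ on $\Lambda$,
\[
\Big\langle\Big(\sum_xf(x)q_x\Big)^2\Big\rangle\leq C'|\Lambda|\Big((\Lip f)^2+e^{-\beta m}\|f\|_\infty^2\Big).
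\]
In particular, on a torus the ground state charge structure factor at momentum $p$ is $O(|p|^2)$.
\end{corollary}
\begin{proof}
Consider the pseudospin rotations \cite{YangZhang}
\[
O_x=\exp\Big(\frac\pi2\eta_x\big(c_{x\uparrow}^\dagger c_{x\downarrow}^\dagger-c_{x\downarrow}c_{x\uparrow}\big)\Big).
\]
The unitary $O_x$ exchanges $\pi_x^+$ and $\pi_x^-$ and acts as the identity on singly occupied states. The product $O_xO_y$ commutes with $\Phi_{\{x,y\}}$.

Fix a loop $\gamma\in\Gamma$, and let $O^{(j)}$ be the product of the $O_x$ over the sites that $\gamma$ occupies during $(\tau_j,\tau_{j+1})$. Reversing all signs on $\gamma$ replaces $G_j$ by $O^{(j)}G_jO^{(j)\dagger}$ and $\Phi_{v_j}$ by $O^{(j)}\Phi_{v_j}O^{(j-1)\dagger}$. Since $O^{(n)}=O^{(0)}$, the trace $\cW(\Gamma)$ is unchanged. In \eqref{eq:identity} we may therefore average $\theta$ over the two orientations of each loop.

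Let $f(\gamma)$ be the sum of $f(x)$ times the charge of $\gamma$ at $(x,0)$. Take $\theta=e^{\ii sf(\gamma)}$ with $s$ real. Its average over orientations is $\cos(sf(\gamma))$, so Theorem~\ref{thm:bound} gives
\[
\big|\big\langle e^{\ii s\sum_xf(x)q_x}\big\rangle-1\big|\leq\exp\Big(\frac{s^2}2\int f(\gamma)^2\,\dd\nu\Big)-1 .
\]
Taking real parts and letting $s\to0$ bounds the second moment by $\int f(\gamma)^2\,\dd\nu$. Only loops through time $0$ contribute. Such a loop with $n$ hops satisfies
\[
|f(\gamma)|\leq(n+1)^2\Lip f+(n+1)\|f\|_\infty\,1_{\{Q(\gamma)\neq0\}} .
\]
The claim follows from \eqref{eq:path}, because $|\delta|\geq\beta$ when $Q(\gamma)\neq0$.
\end{proof}

\paragraph{A transition on the honeycomb lattice.}
Consider \eqref{eq:hubbard} on the honeycomb lattice with nearest-neighbor hopping $t=1$. Giuliani and Mastropietro \cite{GM} proved that there is $U_0>0$ such that the model is a semimetal for $|U|\leq U_0$. Precisely, the two-point function $\langle c_{xs}(\tau)c_{ys}^\dagger\rangle$ has an infinite-volume, zero-temperature limit, whose Fourier transform diverges at the two Dirac points. Such a function cannot decay exponentially in space and imaginary time. For $U>6(1+\sqrt2)$, Theorem~\ref{thm:hubbard} shows that every such limit does.

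\begin{corollary}
For the half-filled honeycomb Hubbard model, let $U_c$ be the infimum of the positive couplings above which the ground state two-point function decays exponentially in space and imaginary time. Then $0<U_0\leq U_c\leq6(1+\sqrt2)$.
\end{corollary}

\section{Conclusion}\label{sec:conclusion}

We have shown that strong on-site repulsion at integer filling produces a Mott insulator on any lattice, whatever the neutral degrees of freedom do. The argument expands only those world lines of charge that a given probe detects, and keeps all the others inside the full Hamiltonian.

Several questions remain open. Our threshold is not the true critical coupling: simulations on the honeycomb lattice give $U_c\approx3.9\,t$ \cite{SOY}, and on the square lattice a gap is expected for every $U>0$. The method gives no information on magnetic order or on the nature of the transition. For long-range interactions, we have verified the freezing condition only on bipartite graphs.

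It would also be interesting to prove an analogue of \eqref{eq:freeze} for electrons in the continuum. This would be a first step toward Mott's original example, a crystal of widely spaced hydrogen atoms.

\begin{thebibliography}{99}\small

\bibitem{Mott} N.~F. Mott, The basis of the electron theory of metals, with special reference to the transition metals, Proc. Phys. Soc. A \textbf{62}, 416 (1949).

\bibitem{IFT} M.~Imada, A.~Fujimori and Y.~Tokura, Metal-insulator transitions, Rev. Mod. Phys. \textbf{70}, 1039 (1998).

\bibitem{Hubbard} J.~Hubbard, Electron correlations in narrow energy bands, Proc. R. Soc. A \textbf{276}, 238 (1963).

\bibitem{LiebWu} E.~H. Lieb and F.~Y. Wu, Absence of Mott transition in an exact solution of the short-range, one-band model in one dimension, Phys. Rev. Lett. \textbf{20}, 1445 (1968).

\bibitem{LLM} E.~H. Lieb, M.~Loss and R.~J. McCann, Uniform density theorem for the Hubbard model, J. Math. Phys. \textbf{34}, 891 (1993).

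\bibitem{KuboKishi} K.~Kubo and T.~Kishi, Rigorous bounds on the susceptibilities of the Hubbard model, Phys. Rev. B \textbf{41}, 4866 (1990).

\bibitem{Ueltschi} D.~Ueltschi, Analyticity in Hubbard models, J. Stat. Phys. \textbf{95}, 693 (1999).

\bibitem{ADHH} D.~Abanin, W.~De Roeck, W.~W. Ho and F.~Huveneers, A rigorous theory of many-body prethermalization for periodically driven and closed quantum systems, Commun. Math. Phys. \textbf{354}, 809 (2017).

\bibitem{GKY} Y.~Goto, T.~Koma and H.~Yoshida, Superconductivity and low energy excitations in an attractive Hubbard model, preprint (2025).

\bibitem{BKU} C.~Borgs, R.~Koteck\'y and D.~Ueltschi, Low temperature phase diagrams for quantum perturbations of classical spin systems, Commun. Math. Phys. \textbf{181}, 409 (1996).

\bibitem{DFF} N.~Datta, R.~Fern\'andez and J.~Fr\"ohlich, Effective Hamiltonians and phase diagrams for tight-binding models, J. Stat. Phys. \textbf{96}, 545 (1999).

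\bibitem{DRS} W.~De Roeck and M.~Salmhofer, Persistence of exponential decay and spectral gaps for interacting fermions, Commun. Math. Phys. \textbf{365}, 773 (2019).

\bibitem{FFU} R.~Fern\'andez, J.~Fr\"ohlich and D.~Ueltschi, Mott transition in lattice boson models, Commun. Math. Phys. \textbf{266}, 777 (2006).

\bibitem{Kohn} W.~Kohn, Theory of the insulating state, Phys. Rev. \textbf{133}, A171 (1964).

\bibitem{LiuLu} K.~Liu and J.~Lu, Error bounds for open quantum systems with harmonic bosonic bath, Quantum (2025), arXiv:2408.04009.

\bibitem{Mascherpa} F.~Mascherpa, A.~Smirne, S.~F. Huelga and M.~B. Plenio, Open systems with error bounds: spin-boson model with spectral density variations, Phys. Rev. Lett. \textbf{118}, 100401 (2017).

\bibitem{AKP} D.~Aharonov, A.~Kitaev and J.~Preskill, Fault-tolerant quantum computation with long-range correlated noise, Phys. Rev. Lett. \textbf{96}, 050504 (2006).

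\bibitem{NgPreskill} H.~K. Ng and J.~Preskill, Fault-tolerant quantum computation versus Gaussian noise, Phys. Rev. A \textbf{79}, 032318 (2009).

\bibitem{BrinkmanRice} W.~F. Brinkman and T.~M. Rice, Single-particle excitations in magnetic insulators, Phys. Rev. B \textbf{2}, 1324 (1970).

\bibitem{FrohlichLieb} J.~Fr\"ohlich and E.~H. Lieb, Phase transitions in anisotropic lattice spin systems, Commun. Math. Phys. \textbf{60}, 233 (1978).

\bibitem{Hirsch} J.~E. Hirsch, Two-dimensional Hubbard model: numerical simulation study, Phys. Rev. B \textbf{31}, 4403 (1985).

\bibitem{RestaSorella} R.~Resta and S.~Sorella, Electron localization in the insulating state, Phys. Rev. Lett. \textbf{82}, 370 (1999).

\bibitem{YangZhang} C.~N. Yang and S.~C. Zhang, $SO_4$ symmetry in a Hubbard model, Mod. Phys. Lett. B \textbf{4}, 759 (1990).

\bibitem{GM} A.~Giuliani and V.~Mastropietro, The two-dimensional Hubbard model on the honeycomb lattice, Commun. Math. Phys. \textbf{293}, 301 (2010).

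\bibitem{SOY} S.~Sorella, Y.~Otsuka and S.~Yunoki, Absence of a spin liquid phase in the Hubbard model on the honeycomb lattice, Sci. Rep. \textbf{2}, 992 (2012).

\end{thebibliography}

\end{document}
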